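\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
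\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}

\title[K-stability up to the Lichnerowicz bound]{K-stability of Fano weighted hypersurfaces up to the Lichnerowicz bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\bP(a_0,\ldots,a_n)$ be a quasi-smooth Fano hypersurface of degree $d$ and index $I_X$, where $a_0\le\dots\le a_n$ divide $d$ and $a_{n-1}<d/2$.

If $a_0=1$, we prove that $X$ is K-stable if and only if $I_X<na_0$, with no generality assumption. The same criterion holds for many other weights, and for all weights when two explicit sections of $X$ are quasi-smooth.

We also show that every such $X$ with $I_X<\dim X$ is K-stable.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a klt Fano variety. Its \emph{stability threshold} is
$$
\delta(X)=\inf_v A_X(v)/S(-K_X;v),
$$
where $v$ runs over divisorial valuations, $A_X$ is the log discrepancy and $S$ is the expected vanishing order. The variety is K-semistable if and only if $\delta(X)\ge1$. It is K-stable if and only if $\delta(X)>1$, and in that case it has a K\"ahler--Einstein metric (see \cite{BJ20,LXZ22}).

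Throughout the paper, $X=(F=0)\subset\bP=\bP(a_0,\ldots,a_n)$ is a well-formed quasi-smooth Fano hypersurface of degree $d$ which is not a linear cone. We assume $a_0\le\dots\le a_n$ and $a_i\mid d$ for all $i$, and we put $d_i=d/a_i$ and $I_X=\sum a_i-d$.

Sano and Tasin \cite[Theorem 1.1]{ST21} used the $\alpha$-invariant to prove that $X$ is K-stable when $I_X=1$ and one of four further conditions holds. They later removed these conditions by proving $\delta(X)\ge na_n/(dI_X)$ for $a_n>1$ \cite{ST24}. For large index, the Lichnerowicz inequality $I_X\le na_0$ of \cite{GMSY07} is necessary for K-semistability. It is sufficient for Fermat equations, and hence for general ones (\cite[Theorem 6.1]{ST21}, see also \cite{LST}). Much less is known about arbitrary members. When all weights are $1$, K-stability was known for $I_X\le2$ and for $\dim X\ge I_X^3$ \cite{AZ22,AZ23}. It was recently proved for cubics, for quartics and for $\dim X\le 2d$ (see \cite{LX26} and the works of Kong--Shen--Zhao--Zhao and Pan--Wu cited there).

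We extend the K-stability statement of \cite[Theorem 1.1]{ST21} from index one to the optimal range of indices.

\begin{theorem}\label{thm:sharp}
Suppose that $X$ satisfies one of the following:
\begin{enumerate}[(i)]
\item $a_0=1$;
\item more generally, there is no $i$ with $(d_0+1)/2<d_i<d_0$;
\item the weights take at most two values;
\item the restrictions of $F$ to the two linear subspaces
$$
\{z_i=0 \text{ if } a_i=a_0\},\qquad \{z_i=0 \text{ if } 2d_i>d_0+1\}
$$
of $\bA^{n+1}$ have no critical point other than the origin.
\end{enumerate}
Then $X$ is K-semistable if and only if $I_X\le na_0$. It is K-stable if and only if $I_X<na_0$ and $a_{n-1}<d/2$.
\end{theorem}

\begin{remark}
Conditions (i)--(iii) involve only the weights, so they apply to every quasi-smooth member, in every dimension. Condition (i) includes smooth hypersurfaces in $\bP^n$. Condition (ii) holds when no weight lies strictly between $a_0$ and $2a_0$. Condition (iv) follows from the genericity condition (GC) of \cite{BGK05}.
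\end{remark}

For arbitrary weights and equations we have the following.

\begin{theorem}\label{thm:all}
Let $\tau_0$ be the minimum of $a_0$ and of the numbers $d/(2d_i-1)$ with $a_i>a_0$. If $I_X\le n\tau_0$, then $X$ is K-semistable. If $I_X<n\tau_0$ and $a_{n-1}<d/2$, then $X$ is K-stable.
\end{theorem}

This removes the generality assumption from \cite[Corollary 1.5]{ST21}.

\begin{corollary}\label{cor}
If $I_X<\dim X$, then $X$ is K-stable and has a K\"ahler--Einstein metric.
\end{corollary}

The corollary is false without the assumption $a_i\mid d$, by the examples of \cite{CFST26}. We do not settle the next question in the range between $n\tau_0$ and $na_0$.

\begin{question}
Does Theorem \ref{thm:sharp} hold without any of (i)--(iv)?
\end{question}

We also make no claim on $\alpha$-invariants, or on K-polystability when two weights equal $d/2$.

The proof studies a valuation computing the stability threshold of a pair $(\bP,cX)$. In Section \ref{sec:deg} we degenerate the pair along it, using \cite{LXZ22}. The partial derivatives degenerate to commuting vector fields along which the limit of $F$ is affine linear. In Section \ref{sec:descent} we use the method of Kawamata's subadjunction \cite{Kaw98} to turn basis type divisors into boundaries on the centre of the valuation. As in \cite{AZ22}, the bases are compatible with two filtrations. In Section \ref{sec:mult} we build two filtrations from the vector fields, and they force the boundary to have large multiplicity. Section \ref{sec:forms} gives the opposite bound, by an orbifold form of the argument of Kobayashi and Ochiai \cite{KO73}. The two bounds are compared in Section \ref{sec:proof}.

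\begin{notation}
The base field is $\bC$. We put $N=n+1$ and $S=\bC[z_0,\ldots,z_n]$. Valuations of a function field are divisorial up to scaling, or trivial, unless we say otherwise. They need not have a centre on the given affine model. For $w=\lambda\ord_G$ and a rational top form $\omega$, we put $w(\omega)=\lambda(1+\ord_G\omega)$.
\end{notation}

\section{A counting lemma}

Let $B=\bigoplus_{m\ge0}B_m$ be a finitely generated graded domain with $B_0=\bC$. By a \emph{filtration} $\cG$ we mean the minimum of finitely many homogeneous valuations. Let $\cG(B_m)$ be the sum of the values of $\cG$ on a compatible basis of $B_m$, and set
$$
\Sigma(\cG)=\dim B\cdot\lim_{m\to\infty}\frac{\cG(B_m)}{m\dim B_m}.
$$
This is $\dim B$ times the usual $S$-invariant. Accordingly, a \emph{basis type divisor} of level $m$ is $\frac{\dim B}{m\dim B_m}\sum\dv g_i$, where $(g_i)$ is a basis of $B_m$. We use the following standard facts (\cite[Sections 2--3]{BJ20}, \cite[Lemma 3.1]{AZ22}).
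\begin{itemize}
\item Two filtrations have a common compatible basis. Hence $\cG\ge\cG_1+\cG_2$ implies $\Sigma(\cG)\ge\Sigma(\cG_1)+\Sigma(\cG_2)$.
\item If $\cG\ge0$, then $\Sigma(\cG)\ge\cG(g)/\deg g$ for every homogeneous $g$ of positive degree.
\item For valuations $w$ on $\Proj B$ and basis type divisors $\cB$ of level $m$, we have $w(\cB)\le(1+o(1))\Sigma(w)$, uniformly in $w$ and $\cB$.
\item For each $\epsilon>0$ there are finitely many generators of $B$ whose monomials give basis type divisors with $w(\cB)\ge\Sigma(w)-\epsilon$ in all large levels.
\end{itemize}

For $0<q<1$, give each element of degree $m$ of a compatible basis of $B$ a probability proportional to $q^m$. Write $\av{\cdot}=(1-q)\bE[\,\cdot\,]$. Since $\av m\to\dim B$, we have $\av{\cG}\to\Sigma(\cG)$ as $q\to1$.

\begin{lemma}\label{lem:count}
Let $\Gamma$ be a set of tuples $(m,\alpha,\nu,\xi)$, where $m,\alpha,\nu\in\mathbb Z_{\ge0}$ and $\xi$ lies in an arbitrary set. Assume that $\Gamma$ has polynomial growth in $m$, and give it the probability proportional to $q^m$. Let $a,e$ be positive integers. The following inequalities hold up to $o(1)$ as $q\to1$.
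\begin{enumerate}[(i)]
\item If $\Gamma$ is stable under adding $(e,1,0)$ to $(m,\alpha,\nu)$, then $e\av\alpha\ge1$.
\item If $\Gamma$ is stable under adding $(-a,0,-1)$ when $\nu>0$, then $a\av\nu\le1$.
\item If $\Gamma$ is stable under adding $(e,1,0)$, and under adding $(-a,1,-1)$ when $\nu>0$, then $e\av\alpha\ge(a+e)\av\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $\Pr(\alpha\ge l)\ge q^{el}$. In (ii) and (iii) we have $\Pr(\nu\ge l)\le q^{al}$. Summing over $l$ proves (i) and (ii), and shows that $\av\nu$ is bounded in (iii).

For (iii), put $\lambda=e\alpha+(a+e)\nu$ and condition on $\xi$, $m-\lambda$ and $l=\lfloor\lambda/e\rfloor$. Each value of $\nu$ then occurs at most once. If $\nu>0$ occurs, so does $\nu-1$: apply the second translation once, and then the first until $l$ is restored. So $\nu$ runs over an interval $[0,\nu_1]$ with $(a+e)\nu_1\le e(l+1)$. The probabilities of these tuples differ by a factor of at most $q^{-e}$. Hence $2(a+e)q^e\bE[\nu]\le\bE[\lambda]+e$, which gives (iii).
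\end{proof}

\section{Degeneration of the ambient pair}\label{sec:deg}

We use the following result of Liu, Xu and Zhuang \cite[Theorems 1.1, 1.2, 4.2 and Section 3]{LXZ22}.

\begin{theorem}\label{thm:LXZ}
Let $(V,\Delta)$ be a log Fano pair of dimension $n$ with $\delta(V,\Delta)<(n+1)/n$. Then $\delta(V,\Delta)$ is rational and is computed by a divisorial valuation. Its associated graded ring is finitely generated, and the central fibre of the induced degeneration is klt.
\end{theorem}

For a rational number $0<c<1$ we define
$$
\tau=\inf_v\frac{A_\bP(v)-c\,v(F)}{\Sigma(v)},\qquad \kappa=\sum_i a_i-cd-N\tau,
$$
where $v$ runs over the nontrivial valuations on $\bP$. Then $\delta(\bP,cX)=N\tau/(N\tau+\kappa)$, so Theorem \ref{thm:LXZ} applies to $(\bP,cX)$ when $\kappa>-\tau$.

\begin{lemma}\label{lem:reduction}
If $\delta(X)\le1$ and $(1-c)d>\delta(X)I_X/n$, then $\tau<(1-c)d$.
\end{lemma}

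\begin{proof}
Let $u$ compute $\delta(X)$ as in Theorem \ref{thm:LXZ}, so that $A_X(u)/\Sigma(u)=\delta(X)I_X/n$. Choose finitely many homogeneous $g_i\in S$ inducing generators of $\gr_u(S/F)$. Lift $u$-compatible bases of $S/F$ to monomials in the $g_i$, and multiply them by powers of $F$. This gives bases of the $S_m$. Along a subsequence, their basis type divisors converge to $\frac1dX+\cB'$, where $\cB'$ is a combination of the $\dv g_i$ and $u(\cB'|_X)=\Sigma(u)$.

If $\tau\ge(1-c)d$, then $(\bP,X+(1-c)d\,\cB')$ is lc. Adjunction gives $A_X(u)\ge(1-c)d\,\Sigma(u)$, a contradiction.
\end{proof}

Fix a number $0<\tau_0\le a_0$. We call a weight $a_i>a_0$ \emph{heavy} if $\tau_0(2d_i-1)\le d$, and \emph{intermediate} otherwise. Both theorems will follow from the next statement.

\begin{proposition}\label{prop:main}
Assume either that no weight is intermediate, or that $\tau_0=a_0$ and condition (iv) of Theorem \ref{thm:sharp} holds. Assume that
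$$
\tau<\tau_0,\qquad \tau<(1-c)d,\qquad \kappa>-\tau .
$$
Then $\kappa\le0$. If $a_{n-1}<d/2$, then $\kappa\le-\gamma\min\{\tau,a_0-\tau\}$, where $\gamma>0$ depends only on $d$ and the weights.
\end{proposition}

We keep these assumptions until the proposition is proved in Section \ref{sec:proof}.

Let $v$ compute $\tau$ as in Theorem \ref{thm:LXZ}, scaled to take integer values on $S$. Put $B=\gr_vS$ and $Y=\Spec B$, and let $f\in B$ be the initial form of $F$. Let $\mathcal Y\to\bA^N\times\bA^1_t$ be the spectrum of the extended Rees algebra. It is the affine cone over a special test configuration, so its central fibre $Y$ is normal and klt.

The ring $B$ is graded by degree and by the value of $v$, which we call the \emph{$v$-weight}. These gradings define an action of $T=\mathbb G_m^2$ and two valuations, $\deg$ and $\eta$. The part $R\subset B$ of $v$-weight zero is normal and is a quotient of $S$. Its spectrum $C\subset Y$ is the cone over the centre $Z$ of $v$. We put $w(\fb)=\min_i w(z_i|_C)/a_i$.

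The residue of $t^{-A_\bP(v)}dz\wedge dt/t$ generates $K_Y$. We call it $\omega$; it has degree $\sum a_i$ and $v$-weight $A_\bP(v)$. For a $T$-invariant valuation $w$ of $\bC(Y)$ we set
$$
A(w)=w(\omega),\qquad \beta(w)=A(w)-c\,w(f)-\tau\Sigma(w).
$$
We may add rational multiples of $\deg$ and $\eta$ to $w$, and $\beta$ is additive under this operation. We have $\beta(\deg)=\kappa$ and $\beta(\eta)=0$.

\begin{lemma}\label{lem:beta}
Every $T$-invariant valuation $w$ satisfies $\beta(w)\ge\kappa\,w(\fb)$.
\end{lemma}

\begin{proof}
After adding multiples of $\deg$ and $\eta$, we may assume that $w(\fb)=0$ and $w\ge0$ on $B$. Choose finitely many bihomogeneous generators $g_i$ of $B$ and a limit $\cB=\sum\lambda_i\dv g_i$ of monomial basis type divisors with $w(\cB)\ge\Sigma(w)-\epsilon$.

Lifting the $g_i$ to $S$ gives a limit $\tilde\cB$ of basis type divisors compatible with $v$. The pair $(\bA^N\setminus0,c\dv F+\tau\tilde\cB)$ is lc, and $v$ is an lc place of it. Take its product with $(\bA^1,0)$. The crepant pull-back to $\mathcal Y$ contains $Y$ with coefficient one. By adjunction, $(Y,c\dv f+\tau\cB)$ is lc away from the fibre of $Y\to C$ over the vertex. The centre of $w$ is not contained in that fibre, so $\beta(w)\ge-\tau\epsilon$.
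\end{proof}

\begin{lemma}\label{lem:fields}
Let $\vartheta_1,\ldots,\vartheta_k$ be commuting bihomogeneous derivations of $B$, of negative $v$-weight and of degrees $-b_j<0$. Assume that they are linearly independent over $\bC(Y)$ and that $\vartheta_i\vartheta_jf=0$ for all $i,j$. Then
$$
\sum_j(1-\tau/b_j)\le c<1-\tau/d.
$$
If all $\vartheta_jf$ vanish, the sum is at most $0$.
\end{lemma}

\begin{proof}
The derivations are locally nilpotent. So $B\subset K[y_1,\ldots,y_k]$, where $K$ is their field of constants, the $y_j$ are bihomogeneous and $\vartheta_j=\partial/\partial y_j$. The form $\omega$ is invariant under the resulting unipotent group. Hence it is $dy_1\wedge\dots\wedge dy_k$ times a top form of $K$.

The valuation $w=-\deg_y$ therefore has $A(w)=-k$, and $w(\fb)=0$ because $R\subset K$. Lemma \ref{lem:count}(ii), applied to leading exponents in $y$, gives $\Sigma(w)\ge-\sum1/b_j$. Finally $w(f)\ge-1$, and $w(f)=0$ in the last case. Apply Lemma \ref{lem:beta}.
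\end{proof}

Let $D$ be the largest amount by which some $\partial/\partial z_i$ lowers $v$. It is finite because $B$ is finitely generated, and positive because $v$ is nontrivial. The partial derivatives induce commuting derivations $\theta_i$ of $B$, of degree $-a_i$ and $v$-weight $-D$, not all zero.

Since $\tau<a_0$, Lemma \ref{lem:fields} shows that $\theta_if\neq0$ whenever $\theta_i\ne0$. Hence $v(F)\ge D$ and $Z\subset X$. By quasi-smoothness, the elements
$$
h_i=(\partial F/\partial z_i)|_C\in R_{d-a_i}
$$
have no common zero on $Z$. In particular one of them is nonzero, so $v(F)=D$ and
$$
\theta_if=h_i,\qquad \theta_iR=0 .
$$
Any two $\theta_i$ with $a_i$ heavy are proportional over $\bC(Y)$. Indeed, a heavy weight satisfies $2/a_i\le1/\tau_0+1/d$, so otherwise Lemma \ref{lem:fields} would give $\tau>\tau_0$.

Choose $i$ with $h_i\ne0$ and $a_i$ maximal, and put $b=a_i$, $\theta=\theta_i$ and $h=h_i$. The rational vector field $\partial=\theta/h$ satisfies $\partial f=1$. Let
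$$
E=\sum m_PP\le\dv h
$$
be its polar divisor on $Y$. Since $\partial$ has degree $-d$, Lemma \ref{lem:fields} shows that $E\ne0$. If $\theta_i\neq0$ is proportional to $\theta$, then $\theta_i=h_i\partial$ and so $\dv h_i\ge E$. This applies to all nonzero $\theta_i$ with $a_i$ heavy.

Let $K$ be the field of constants of $\theta$. Then $B\subset K[f]$, and we write $\deg_f$ for the degree in $f$. As above, $\sigma_f:=-\Sigma(-\deg_f)\le1/b$.

\begin{lemma}\label{lem:wP}
For a component $P$ of $E$ define $w_P(\sum g_jf^j)=\min\ord_Pg_j$, where $g_j\in K$. Then
$$
w_P(f)=0,\qquad A(w_P)=1-m_P,\qquad w_P\ge\ord_P-m_P\deg_f\ \text{ on }B .
$$
\end{lemma}

\begin{proof}
Let $\pi$ be a local equation of $P$. The vector field $\pi^{m_P}\partial$ does not vanish along $P$. It is tangent to $P$, because it kills $h$ and $\ord_Ph>0$. Write $\omega=df\wedge\omega'$, where $\omega'$ is the contraction of $\omega$ with $\partial$, a top form of $K$. Then $\omega'$ has order $1-m_P$ as a section of $\Omega^{n}(\log P)$. This order equals $(\ord_P|_K)(\omega')$, which is $w_P(\omega)$.

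For $g=\sum g_jf^j$ we have $j!\,g_j=\sum_i(-f)^i\partial^{i+j}g/i!$. Each application of $\partial$ lowers $\ord_P$ by at most $m_P$, which gives the inequality.
\end{proof}

\begin{lemma}\label{lem:vertex}
Proposition \ref{prop:main} holds if some component $P$ of $E$ lies over the vertex of $C$.
\end{lemma}

\begin{proof}
Put $u=\ord_P$ and $\rho=u(\fb)>0$. Some $z_i$ and some $h_j$ do not vanish at the centre of $u$ on $Z$. So $\rho a_i$ and $\rho(d-a_j)$ are integers, hence so is $\rho a_j$. Thus $\Sigma(u)\ge\rho\ge1/b\ge\sigma_f$. Lemmas \ref{lem:beta} and \ref{lem:wP} give
\begin{equation}\label{eq:vertex}
\kappa\rho\le-(m_P-1)(1-\tau/b)-\tau(\Sigma(u)-\sigma_f)\le0 .
\end{equation}

Now assume $a_{n-1}<d/2$. If $a_n=d/2$, then $z_n^2$ occurs in $F$. So we can always take $a_i\le d/3$. Then $\rho d\ge3$, and the integer $u(h)\ge\rho(d-b)$ is at least $2$.

If $m_P=u(h)$, then $m_P-1\ge\rho/2$, and \eqref{eq:vertex} gives $\kappa\le-(1-\tau/a_0)/2$. If $m_P<u(h)$, then $\theta^l$ maps $B$ into $\{u\ge l\}$ with kernel $\{\deg_f<l\}$. Hence $\Pr(\deg_f\ge l)\le q^{bl}\Pr(u\ge l)$. Summing over $l$ and using Jensen's inequality, we get
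$$
\sigma_f\le\frac{1-\exp(-b\Sigma(u))}{b}\le\frac23\Sigma(u),
$$
because $b\Sigma(u)\ge1$. Then \eqref{eq:vertex} gives $\kappa\le-\tau/3$.
\end{proof}

\section{A boundary on the centre}\label{sec:descent}

To combine derivations of different degrees, we adjoin variables $x_1,\ldots,x_N$ of degree $1$ and $v$-weight $0$. Put $B^+=B[x]$ and $R^+=R[x]$, with spectra $Y^+$ and $C^+$. On $Y^+$ we define $A$ by means of $\omega\wedge dx$. Extending a valuation of $B$ monomially by $w(x_i)=0$ does not change $A$ or $\Sigma$. All bases in this section consist of bihomogeneous elements.

\begin{lemma}\label{lem:klt}
Let $\tau'<\tau$ and let $\cB$ be a basis type divisor of $B^+$ of level $m\gg0$. Let $C_1\subset C$ be an irreducible subcone other than the vertex. Then $(Y^+,c\dv f+\tau'\cB)$ is klt at the generic point of $C_1\times\bA^N$.
\end{lemma}

\begin{proof}
Suppose that a $T$-invariant valuation $w$ shows the contrary. We may replace the basis by one compatible with both $w$ and the order of vanishing along $x=0$, since this does not decrease $w(\cB)$. Now scale $x$ to $0$. The limit basis is a union of bases of the spaces $B_j\otimes\bC[x]_{m-j}$. By semicontinuity, the limit pair is not klt along $C_1\times\bA^N$. So its restriction $(Y,c\dv f+\tau'\cB_0)$ to a general value of $x$ is not klt along $C_1$.

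Put $M_j=\dim\bC[x]_{m-j}$. An $l$-dimensional subspace of $B_j\otimes\bC(x)$ projects injectively to some $l$ coordinates, so it contains at most $lM_j$ elements of our basis. The same holds for subspaces of $B_j$ after a general specialization of $x$. Hence any valuation $w'$ has mean at most $w'(B_j)/\dim B_j$ on the specialized elements of degree $j$.

The mean of $j/m$ tends to $1/2$, and $\dim B^+=2N$. Therefore $w'(\cB_0)\le(1+o(1))\Sigma(w')$, uniformly for invariant $w'$ whose centre contains $C_1$. Such a $w'$ has $w'(\fb)=0$, and we contradict Lemma \ref{lem:beta}.
\end{proof}

\begin{proposition}\label{prop:descent}
For $i=1,2$ let $\cG_i$ be the minimum of a finite set $\mathcal W_i$ of $T$-invariant valuations of $\bC(Y^+)$ which are nonnegative on $R^+$. Let $\mu$ be a homogeneous valuation of $R$ with $\mu(\fb)=1$, and let $\mu^+$ be its monomial extension with $\mu^+(x_j)=1$.

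Then for every $\epsilon>0$ there is an effective $\bQ$-divisor $\psi$ on $C^+$, with $K_{C^+}+\psi$ $\bQ$-Cartier, whose log discrepancies satisfy
\begin{align*}
A_\psi(\mu^+)&\ge\kappa+N(1-\tau)-\epsilon,\\
A_\psi(w|_{R^+})&\le A(w)-c\,w(f)-\tau\Sigma(\cG_i)+\epsilon\qquad(w\in\mathcal W_i).
\end{align*}
\end{proposition}

\begin{proof}
Let $Y^\circ\subset Y^+$ be the complement of $C^+$ and of the fibre over the vertex of $C^+$. The quotient $V=Y^\circ/T$ is normal and projective, and $\pi\colon V\to Z^+=\Proj R^+$ has connected fibres. Fix a bigraded piece of $B^+$ of positive $v$-weight without base points on $Y^\circ$.

Take a rational $\tau'<\tau$ close to $\tau$, and a basis type divisor $\cB$ of large level compatible with $\cG_1$ and $\cG_2$. Let $g$ be general in the fixed piece, and put
$$
\cD=c\dv f+\tau'\cB+\lambda\dv g,
$$
where $\lambda$ is determined by $A_\cD(\eta)=0$. Since $\beta(\eta)=0$, the number $\lambda$ is positive and arbitrarily small. Thus $\kappa'=A_\cD(\deg)$ is arbitrarily close to $\kappa+N(1-\tau)$. For $w\in\mathcal W_i$, the number $A_\cD(w)$ is arbitrarily close to $A(w)-c\,w(f)-\tau\Sigma(\cG_i)$.

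As $A_\cD(\eta)=0$, the pair $(Y^\circ,\cD)$ descends crepantly to an effective pair $(V,\Delta)$ with $K_V+\Delta\sim_\bQ-\kappa'\pi^*\cO(1)$. For $C_1$ as in Lemma \ref{lem:klt}, this pair is klt over the generic point of the image of $C_1\times\bA^N$ in $Z^+$. Indeed, the non-klt locus of $(Y^+,c\dv f+\tau'\cB)$ is closed and $T$-invariant, so it contains its own image in $C^+$. The general $g$ is handled by Bertini's theorem.

We apply the canonical bundle formula \cite[Theorem 0.2]{Amb04}. On a sufficiently high resolution $Z'\to Z^+$ it gives
$$
K_{Z'}+\Delta'+M\sim_\bQ-\kappa'\cO(1),
$$
where $M$ is nef and $A_{Z',\Delta'}(u)$ is the infimum of $A_{V,\Delta}$ over the valuations restricting to $u$. The valuation $\mu^+-\deg$ has a centre of the form $C_1\times\bA^N$, so $A_{Z',\Delta'}$ is nonnegative on its restriction.

For a small rational $\epsilon'>0$, the class $M+\epsilon'\cO(1)$ is nef and big. Represent it by an effective divisor of order at most $\epsilon'$ along this last valuation. Adding this divisor to $\Delta'$ and passing to the cone, we obtain $\psi$ with $A_\psi(\deg)=\kappa'-\epsilon'$ and $A_\psi(\mu^+)\ge\kappa'-2\epsilon'$.

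Moreover, $A_\psi(w|_{R^+})\le A_\cD(w)$ for every invariant $w$ which is nonnegative on $R^+$. To see this, move the centre of $w$ into $Y^\circ$ by adding multiples of $\deg$ and $\eta$. Finally, each homogeneous prime divisor of $C^+$ is dominated by an invariant prime divisor of $Y^+$, on which $A_\cD\le1$. So $\psi$ is effective.
\end{proof}

\section{Multiplicity computation}\label{sec:mult}

By Lemma \ref{lem:vertex} we may assume from now on that no component of $E$ lies over the vertex of $C$.

\subsection{A local ring in which $E$ is principal}
For a component $P$ of $E$, write $\ord_P|_R=k_P\ord_{E_P}$, where $E_P$ is a prime divisor over $C$. Put $n_P=\lceil m_P/k_P\rceil$ and
$$
J_l=\{g\in R\mid \ord_{E_P}g\ge ln_P\text{ for all }P\}.
$$
Thus $J_1=\{g\in R\mid\dv g\ge E\}$. The algebra $\bigoplus J_l$ is the part of $v$-weight zero of $\bigoplus\cO_Y(-l\sum k_Pn_PP)$. It is finitely generated by \cite{BCHM}, since $Y$ is klt.

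Fix a sufficiently divisible $l$ and let $C^\dagger\to C$ be the blow-up of $J_l$. It is normal, and $J_l\cO_{C^\dagger}=\cO(-lE^\dagger)$. Here $E^\dagger$ contains all exceptional divisors, and each of its components is some $E_P$ with coefficient $n_P$.

From a finite set of homogeneous generators of $J_l$, keep those which generate $J_l\cO_{C^\dagger}$ at some point over the vertex. They generate it everywhere, by properness and homogeneity. Let $g_E$ be one of largest degree, and write this degree as $le_E$. Let $o$ be the generic point of a component of the fibre over the vertex at which $g_E$ is a generator.

Let $\cO$ be a local ring over $o$ of the normalization of $C^\dagger$ in $\bC(C)(s)$, where $s^l=g_E$. This cover is \'etale in codimension one at $o$, and $\dv s$ is the pull-back of $E^\dagger$. Put $\ell=\dim\cO$. We have $2\le\ell\le n$, because no $E_P$ lies over the vertex.

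The ideal $R_d\cO$ is primary to the maximal ideal. We call the components $G$ of the closed fibre of its normalized blow-up \emph{Rees divisors}. They are projective of dimension $\ell-1$ over the residue field $k_\cO$, and they map finitely to $Z_{k_\cO}$. So it makes sense to say that a homogeneous element of $R$ vanishes at a point of $G$. We put $\mu_G=\ord_G/\ord_G(\fb)$. Its restriction to $R$ is homogeneous, and $\mu_G(s)\ge e_E$.

\begin{lemma}\label{lem:gE}
If a homogeneous $g\in J_1$ does not vanish at $p\in G$, then $g_E$ does not vanish at $p$, and $e_E\le\deg g$.
\end{lemma}

\begin{proof}
Let $u$ be a valuation centred at $p$ with $u(\fb)=1$. Since $g^l\in J_l$, one of the generators $g'$ that we kept does not vanish at $p$. Then
$$
le_E\le u(g_E)\le u(g')=\deg g'\le le_E .
$$
So $u(g_E)=\deg g_E$, and $le_E\le u(g^l)=l\deg g$.
\end{proof}

We set
$$
e_*=\min\{e_E,d-b\},\qquad b_*=d-e_*,\qquad \phi(x)=(d-x)(1-\tau/x).
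$$

\begin{lemma}\label{lem:first}
Let $\cG_1=\min_Pw_P/m_P$. Then $\Sigma(\cG_1)\ge1/e_*-1/b_*$, and $b\le b_*\le d/2$.
\end{lemma}

\begin{proof}
One of $g_E$ and $h^l$ is an element $g\in R$ of degree $le_*$ with $\dv g\ge lE$. So $\Sigma(\min_P\ord_P/m_P)\ge1/e_*$. The operator $g\partial^l$ preserves $B$, has degree $-lb_*$ and lowers $\deg_f$ by $l$. Hence $\Pr(\deg_f\ge jl)\le q^{jlb_*}$, and $\sigma_f\le1/b_*$. The first claim now follows from Lemma \ref{lem:wP}.

Put $\sigma=1+\tau/e_*-\tau/b_*>0$. As $w_P(\fb)=0$, Lemma \ref{lem:beta} gives $0\le\beta(w_P)\le1-m_P\sigma$. Hence $\sigma\le1$, that is, $b_*\le e_*$.
\end{proof}

\subsection{The second filtration}
Let $a$ be one of the weights, and let $\fh_a\subset\cO$ be the ideal generated by the $h_i$ with $a_i\ge a$. Fix an integer $r$ with $1\le r<\hgt\fh_a$. Put $e=d-a$ and $L=\ell+N-1$. Let $\cO^+$ be the localization of $\cO[x]$ at the ideal generated by $x$ and the maximal ideal of $\cO$. It has dimension $L+1$.

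Consider the space
$$
\Theta=\sum_{a_i\ge a}\bC[x]_{a_i-a}\,\theta_i
$$
of commuting derivations of $B^+$ of degree $-a$. Let $k$ be its rank over $\bC(Y^+)$. We have $k\ge2$, since otherwise $\fh_a\subset(s)$ would have height one.

After inverting a bihomogeneous invariant, we can write $Y^+$ as $W\times\bA^k$, with $\Theta$ acting by translations that span $\bC^k$ at each point of $W$. Shrinking $W$, we assume that it maps smoothly onto a smooth open subset $\Omega\subset C^+$. We also assume that $g_E$ does not vanish on $\Omega$, and that $\Theta f\subset R^+_e$ has no base point there.

Choose general $\vartheta_0,\vartheta_1,\ldots\in\Theta$ and put $t_i=\vartheta_if$ for $1\le i\le r$. Let $t_{r+1},\ldots,t_L$ be general in $R^+_d$. We have the following.
\begin{enumerate}[(a)]
\item The locus $V(t)=V(t_1,\ldots,t_L)$ is smooth of codimension $L$ in $\Omega$.
\item At the generic point of each component $\Lambda$ of $V(t)\subset W$, the fields $\vartheta_0,\ldots,\vartheta_{k-1}$ are independent and $\vartheta_0f$ is a unit.
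\item The ideal $(t)\cO^+$ has height $L$, and its minimal primes lie over $\Omega$.
\end{enumerate}
Item (a) is Bertini's theorem. For (b), note that at a point of $W$ the map $\vartheta\mapsto\vartheta f$ factors through a nonzero linear form on $\bC^k$. So the condition holds on a dense open subset of the irreducible incidence variety of pairs (choice of the $\vartheta_i$ and $t_i$, point of $V(t)$). A dimension count gives (b).

For (c), the base locus of $\Theta f$ in $\Spec\cO^+$ lies in $V(\fh_a)\cup V(x)$, so it has codimension at least $r+1$. Hence $V(t_1,\ldots,t_r)$ has codimension $r$, and its part outside $\Omega$ has codimension at least $r+1$. The remaining $L-r$ equations cut that part down to the closed point.

Put $k'=\min\{r,k-1\}$ and $M=d(r-k')$. For each $\Lambda$ we have $B^+\subset\cO_{W,\Lambda}[y_0,\ldots,y_{k-1}]$, with $y_j$ bihomogeneous and $\vartheta_j=\partial/\partial y_j$. Let $w_\Lambda$ be the monomial valuation with
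$$
w_\Lambda(t_i)=\deg t_i,\qquad
w_\Lambda(y_j)=\begin{cases}-M-e&\text{if }1\le j\le k',\\-M&\text{otherwise.}\end{cases}
$$

\begin{lemma}\label{lem:second}
Let $\cG_2=\min_\Lambda w_\Lambda$. For every $\Lambda$ we have
$$
A(w_\Lambda)-c\,w_\Lambda(f)-\tau\Sigma(\cG_2)\le\sum_i\deg t_i-\tau L-r\phi(a).
$$
\end{lemma}

\begin{proof}
Since $f-\sum_{j<k}(\vartheta_jf)y_j\in\cO_{W,\Lambda}$, we have
\begin{equation}\label{eq:Aw}
w_\Lambda(f)\ge-M,\qquad A(w_\Lambda)=\sum\deg t_i-k'e-kM .
\end{equation}
Suppose that $k'<i\le r$, so that $k'=k-1$. Write $\vartheta_i=\sum_{j<k}c_{ij}\vartheta_j$ with $c_{ij}\in\cO_{W,\Lambda}$. Applying this to $f$ gives
$$
c_{i0}=\Big(t_i-\sum_{j\ge1}c_{ij}t_j\Big)\Big/\vartheta_0f .
$$
It follows that each of $\vartheta_1,\ldots,\vartheta_r$ raises every $w_\Lambda$ by at least $M+e$. Each of $\vartheta_0,\ldots,\vartheta_{k-1}$ raises every $w_\Lambda$ by at least $M$.

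Order the components $\Lambda$. On each choose a general closed point $p$ and a flag valuation at $p$. For $k'<i\le r$ put
$$
t_i'=t_i-\sum_{j\ge1}c_{ij}(p)t_j,\qquad \vartheta_i'=\vartheta_i-\sum_{j\ge1}c_{ij}(p)\vartheta_j,
$$
and put $t_i'=t_i$ for the other $i$.

To a nonzero $g\in B^+_m$ we attach the following data. Take the first $\Lambda$ with $w_\Lambda(g)=\cG_2(g)$. The initial form of $g$ lies in $\cO_{\Lambda,p}[t',y]$. Let $\xi$ be the smallest flag value of its coefficients. The terms of value $\xi$ give a polynomial in $\bC[t',y]$, and we let $(t')^\alpha y^\nu$ be its leading monomial for a fixed monomial order. Elements with the same data have a linear combination in which this leading term cancels. So the tuples $(m,\Lambda,\xi,\alpha,\nu)$ that occur index a basis compatible with $\cG_2$. On this basis
$$
\cG_2=\sum_i\alpha_i\deg t_i-e\sum_{j=1}^{k'}\nu_j-M\sum_{j=0}^{k-1}\nu_j .
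$$

On the polynomial in $\bC[t',y]$, the operators $t_i'$, $\vartheta_j$ (for $j<k$) and $\vartheta_i'$ act as $t_i'$, $\partial/\partial y_j$ and a nonzero multiple of $t_i'\,\partial/\partial y_0$. When the result is nonzero, $\xi$ is unchanged, and so is $\Lambda$ by the bounds above. Lemma \ref{lem:count} therefore gives, up to $o(1)$,
$$
\av{\alpha_i}\deg t_i\ge1,\qquad \av{\nu_j}\le1/a,\qquad e\av{\alpha_i}\ge d\av{\nu_0}\quad(k'<i\le r).
$$
The last $r-k'$ inequalities cancel the term $M\nu_0$, and we obtain
$$
\Sigma(\cG_2)\ge L-(r-k')-\big(k'e+(k-1)M\big)/a .
$$
By \eqref{eq:Aw}, the left hand side of the lemma is at most
$$
\sum\deg t_i-\tau L-(r-k')\big((1-c)d-\tau\big)-(1-\tau/a)\big(k'e+(k-1)M\big).
$$
We conclude because $(1-c)d>\tau$ and $k'e+(k-1)M\ge re$.
\end{proof}

\subsection{The main inequality}
We say that $\iota$ is \emph{admissible} for a Rees divisor $G$ if there is a nonzero top form $\omega_0$, without poles along the divisors of $\Spec\cO$, such that $\mu_G(\omega_0)\le\iota$.

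\begin{proposition}\label{prop:ineq}
Let $\iota$ be admissible for some Rees divisor, and let $0\le r<\hgt\fh_a$. Then
$$
\kappa\le\iota-\ell\tau-\phi(b_*)-r\phi(a).
$$
\end{proposition}

\begin{proof}
Since $\hgt\fh_{a_0}=\ell\ge2$, the case $r=0$ follows from the case $a=a_0$, $r=1$. So assume $r\ge1$. Apply Proposition \ref{prop:descent} to $\cG_1$, $\cG_2$ and $\mu=\mu_G$. We omit errors that tend to zero with $\epsilon$. Let $\psi^+$ be the crepant pull-back of $\psi$ to $\Spec\cO^+$, and recall that $\sigma=1+\tau/e_*-\tau/b_*\in(0,1]$.

By Lemmas \ref{lem:wP} and \ref{lem:first}, the crepant coefficient of $E_P\times\bA^N$ is at least
$$
1-\frac{1-m_P\sigma}{k_P}\ge\sigma\,\frac{m_P+k_P-1}{k_P}\ge\sigma n_P .
$$
So $\psi^+\ge\sigma\dv s$, and
$$
\psi'=\dv(\omega_0\wedge dx)+\psi^+-\sigma\dv s
$$
is an effective $\bQ$-Cartier divisor on $\Spec\cO^+$.

Let $u$ be the monomial valuation with $u(t_i)=\deg t_i$ at a minimal prime of $(t)\cO^+$. By (c), it agrees on $R^+$ with some $w_\Lambda$. So Lemma \ref{lem:second} gives $u(\psi')\ge\tau L+r\phi(a)$.

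Up to scaling, these $u$ are all the Rees valuations of the ideal $(t_i^{de/\deg t_i})_i$. Indeed, the fibres of its normalized blow-up have dimension at most $L-1$, so every divisor over $V(t)$ dominates a component of $V(t)$. Since $\mu^+(t_i)\ge\deg t_i$, we deduce $\mu^+(\psi')\ge\tau L+r\phi(a)$. Hence
\begin{align*}
\kappa+N(1-\tau)\le A_\psi(\mu^+)&=\mu(\omega_0)+N-\sigma\mu(s)-\mu^+(\psi')\\
&\le\iota+N-\sigma e_*-\tau L-r\phi(a).
\end{align*}
Now use $\sigma e_*=\tau+\phi(b_*)$ and $L+1=\ell+N$.
\end{proof}

\section{Forms of small order}\label{sec:forms}

\begin{lemma}\label{lem:forms}
Let $G$ be a Rees divisor.
\begin{enumerate}[(i)]
\item If the $h_i$ with $a_i=a_0$ have no common zero on $G$, then $\ell a_0$ is admissible.
\item If no weight is intermediate, then $(\ell-1)a_0+b_*$ is admissible.
\item If the $\mu_G$-initial forms of $z_{i_1},\ldots,z_{i_\ell}$ are algebraically independent over $k_\cO$, and none of these variables vanishes identically on $G$, then $\sum_j a_{i_j}$ is admissible.
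\end{enumerate}
\end{lemma}

\begin{proof}
For (iii), take the wedge product of the $dz_{i_j}$ and of the differentials of lifts of a transcendence basis of $k_\cO$.

For (i) and (ii), put $\rho=\ord_G(\fb)$. Take a log resolution $U$ of $R_d\cO$, and let $\tilde G\subset U$ be the divisor corresponding to $G$. Write $R_d\cO_U=\cO_U(-\rho d\,\Phi)$. The $\bQ$-divisor $\Phi$ has coefficient one along $\tilde G$. The divisor $-\Phi$ is relatively nef, and its restriction to $\tilde G$ is big. Put
$$
\mathcal L_m=\cO_U(K_U+\tilde G-\lfloor m\Phi\rfloor)|_{\tilde G},\qquad \chi(m)=h^0(\mathcal L_m)\qquad(m\ge1).
$$
By Kawamata--Viehweg vanishing, $\mathcal L_m$ has no higher cohomology and its sections lift to $U$. So $m/\rho$ is admissible whenever $\chi(m)\neq0$. By bigness, $\chi$ is not identically zero.

Suppose that $g_1,\ldots,g_\ell\in\cO$ satisfy $\dv g_i\ge m_i\Phi$ with $m_i=\ord_Gg_i$. Suppose also that near each point of $\tilde G$ equality holds for some $i$. Then the $g_i$ define maps $\mathcal L_m\to\mathcal L_{m+m_i}$ whose Koszul complex is exact. Thus $\chi$ satisfies the linear recurrence with characteristic polynomial $\prod(\zeta^{m_i}-1)$. General elements of $R_d$ give the polynomial $(\zeta^{\rho d}-1)^\ell$.

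In case (i), general combinations of the $h_i$ with $a_i=a_0$ give $(\zeta^{\rho(d-a_0)}-1)^\ell$. The greatest common divisor of the two polynomials divides $(\zeta^{\rho a_0}-1)^\ell$. So $\chi$ satisfies a recurrence of order $\ell\rho a_0$, and it cannot vanish for all $1\le m\le\ell\rho a_0$. This proves (i).

For (ii) we may assume that (i) does not apply, since $b_*\ge a_0$. All $h_i$ with $a_i>a_0$ lie in $J_1$. By Lemma \ref{lem:gE}, $g_E$ does not vanish identically on $G$, and $e_E<d$. The same lemma shows that the $h_i$ with $a_i=a_0$ have no common zero on $G\cap(g_E=0)$, which has dimension $\ell-2$. So we can use $s$ together with $\ell-1$ general combinations of them. This gives the polynomial $(\zeta^{\rho(d-a_0)}-1)^{\ell-1}(\zeta^{\rho e_E}-1)$. Its greatest common divisor with $(\zeta^{\rho d}-1)^\ell$ divides
$$
(\zeta^{\rho a_0}-1)^{\ell-1}(\zeta^{\rho(d-e_E)}-1).
$$
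Since $d-e_E\le b_*$, we conclude as before.
\end{proof}

\section{Proof of Theorems \ref{thm:sharp} and \ref{thm:all}}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:vertex} we are in the situation of Section \ref{sec:mult}. Note that $\phi(x)=(d/x-1)(x-\tau)$.

\medskip
\noindent\textbf{Case 1: no weight is intermediate, or $b=a_0$.}
By Lemma \ref{lem:forms}, the number $(\ell-1)a_0+b_*$ is admissible. Since $b_*\le d/2$, we have $\phi(b_*)\ge b_*-\tau$. Proposition \ref{prop:ineq} with $a=a_0$ and $r=\ell-1$ gives
$$
\kappa\le-(\ell-1)(d_0-2)(a_0-\tau).
$$
This suffices, because $\ell\ge2$, and $d_0\ge3$ when $a_{n-1}<d/2$.

\medskip
\noindent\textbf{Case 2: some weight is intermediate and $b>a_0$.}
Now $\tau_0=a_0$, $d_0\ge4$, and condition (iv) holds. The weights which are not heavy are at most $a^\circ=2d/(d_0+2)$. Let $a'$ be the smallest weight bigger than $a_0$, and put $j=\hgt\fh_{a'}\ge1$.

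If $j<\ell$, the strict transform of a component of $V(\fh_{a'})$ of codimension $j$ meets some Rees divisor $G$ in a subvariety of dimension $\ell-j-1$. On it all $h_i$ with $a_i>a_0$ vanish. By the first part of (iv), the variables of weight $a_0$ have no common zero there. So $\ell-j$ of them are algebraically independent on $G$. If $j=\ell$, let $G$ be any Rees divisor.

By Lemma \ref{lem:gE}, all $h_i$ with $a_i$ heavy vanish on $G\cap(g_E=0)$, which has dimension at least $\ell-2$. By the second part of (iv), the variables of weight at most $a^\circ$ have no common zero there. So $\ell-1$ of them are algebraically independent on $G$.

Finally, the variables of weight at most $\bar a$ have no common zero on $Z$, where
$$
\bar a=\begin{cases}a^\circ&\text{if $b$ is not heavy,}\\ d/2&\text{if }b=a_{n-1}=d/2,\\ d/3&\text{otherwise.}\end{cases}
$$
The first line follows from (iv). For the last, consider a point of $Z$ at which only variables of weight $d/2$ are nonzero. Only the $h_i$ with $a_i=d/2$ can be nonzero there, so $b=d/2$. By the Euler identity, there are at least two variables of this weight.

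Extending algebraically independent sets, we see from Lemma \ref{lem:forms}(iii) that $(\ell-j)a_0+(j-1)a^\circ+\bar a$ is admissible. Apply Proposition \ref{prop:ineq} with $(a,r)=(a_0,\ell-1)$ and with $(a,r)=(a',j-1)$. Averaging with coefficients $\frac1{d_0-1}$ and $\frac{d_0-2}{d_0-1}$ gives
\begin{equation}\label{eq:final}
\kappa\le(j-1)\Big(a^\circ-a_0-\frac{d_0-2}{d_0-1}\phi_0(a')\Big)+\big(\bar a-a_0-\phi_0(b_*)\big).
\end{equation}
Here $\phi_0(x)=(d/x-1)(x-a_0)$, and we used $\phi(x)\ge\phi_0(x)+a_0-\tau$ for $x\le d/2$.

The function $\phi_0$ is concave, and $a',b_*\in[d/(d_0-1),d/2]$. So $\phi_0(a')$ and $\phi_0(b_*)$ are at least $a_0\frac{d_0-2}{d_0-1}$. On the other hand,
$$
a^\circ-a_0=a_0\,\frac{d_0-2}{d_0+2}<a_0\Big(\frac{d_0-2}{d_0-1}\Big)^2 .
$$
So the first term of \eqref{eq:final} is nonpositive. If $b$ is not heavy, the second term is at most a negative constant depending only on $a_0$ and $d_0$.

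If $b$ is heavy, then $b_*\in[2d/(d_0+1),d/2]$, and so $\phi_0(b_*)\ge a_0(d_0-3)/2$. When $\bar a=d/3$, the second term is therefore at most $-a_0/6$. When $\bar a=d/2$, we have $b_*=d/2$ and the second term is zero. This last case requires $a_{n-1}=d/2$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
With the given $\tau_0$, no weight is intermediate. Note that $\tau<(1-c)d$ implies $\kappa>I_X-n\tau$.

Suppose that $I_X\le n\tau_0$ and $\delta(X)<1$. Choose $c$ with $\delta(X)I_X/n<(1-c)d<I_X/n$. By Lemma \ref{lem:reduction} we have $\tau<(1-c)d<\tau_0$ and $\kappa>0$. This contradicts Proposition \ref{prop:main}.

Suppose that $I_X<n\tau_0$, $a_{n-1}<d/2$ and $\delta(X)=1$. Choose $c$ with $(1-c)d=I_X/n+\epsilon<\tau_0$, where $\epsilon>0$ is small. Lemma \ref{lem:reduction} gives $\tau<I_X/n+\epsilon$, so $\kappa>-n\epsilon$. If $\tau\le I_X/n$, then $\kappa>0$, which is impossible as before. So $\tau>I_X/n$, and $\kappa>-\tau$. Proposition \ref{prop:main} gives
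$$
n\epsilon>\gamma\min\{I_X/n,\ a_0-I_X/n-\epsilon\},
$$
which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Condition (i) implies (ii), and under (ii) the number $\tau_0$ of Theorem \ref{thm:all} equals $a_0$. Under (iv), the proof above applies with $\tau_0=a_0$. If (iii) holds and (ii) does not, then the second subspace in (iv) is the origin. The derivatives $\partial F/\partial z_i$ with $a_i=a_0$ vanish on the first subspace, because $a_n\nmid d-a_0$. So (iv) follows from quasi-smoothness. This proves that the stated conditions are sufficient.

For the converse, let $H$ be a component of $X\cap(z_0=0)$. Then $A_X(H)=1$ and $\Sigma(\ord_H)\ge1/a_0$, so $\delta(X)\le na_0/I_X$. If $a_{n-1}=d/2$, quasi-smoothness makes the quadratic form in the variables of weight $d/2$ nondegenerate. After a change of coordinates, $F=z_{n-1}z_n+F_1(z_0,\ldots,z_{n-2})$. Then $\mathbb G_m$ acts nontrivially on $X$, so $X$ is not K-stable.
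\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $a_i>a_0$ we have $d/(2d_i-1)>a_i/2\ge1$, so $\tau_0\ge1$. If $a_{n-1}=d/2$, then $I_X=a_0+\dots+a_{n-2}\ge\dim X$, which is excluded. So Theorem \ref{thm:all} applies.
\end{proof}

\begin{example}
If $a_0=1$ and $a_{n-1}<d/2$, then $X$ is K-stable exactly when $\sum(a_i-1)\le d-2$. For instance, every quasi-smooth $X_6\subset\bP(1^{(m)},2^{(4)})$ with $m\ge2$ is K-stable, where exponents denote repeated weights. It is singular along a surface, and its index equals its dimension. The bound of \cite{ST24} gives only $\delta(X)\ge\frac{m+3}{3(m+2)}$ here.
\end{example}

\begin{example}
Let $X_{12}\subset\bP(3^{(m)},4^{(l)})$ be quasi-smooth, with $m,l\ge2$. The Fermat member is K-unstable for $l\ge10$ by \cite[Section 6]{ST21}. By Theorem \ref{thm:sharp}(iii), every member is K-stable for $l\le8$, K-semistable but not K-stable for $l=9$, and K-unstable for $l\ge10$.
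\end{example}

\end{document}
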